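\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathcal E}
\newcommand{\II}{\mathrm{II}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem*{Def*}{Definition}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Source and attenuation in emission tomography]{Recovering both the source and the attenuation in emission tomography}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The identification problem of emission tomography asks whether the attenuated X-ray transform determines both the source and the attenuation. We study it in dimensions $\geq 3$, on compact manifolds with strictly convex boundary that carry a strictly convex function. We prove uniqueness for every smooth attenuation and a generic smooth source. The competing pair is arbitrary, except that its attenuation must be correct near the umbilic points of the boundary. For ellipsoids in $\R^3$ other than balls this condition can be dropped. Near a non-umbilic boundary point where the source does not vanish, local data determine both functions without any genericity assumption. The proofs combine pseudo-linearization and layer stripping with a local inversion theorem for ray transforms whose matrix weight is not injective. The same results hold for positron emission tomography.
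\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a compact connected Riemannian manifold with boundary, of dimension $n$. Given real functions $a,f\in C^\infty(M)$ and a unit speed geodesic $\gamma:[0,T]\to M$ joining two boundary points, set
\[
I_af(\gamma)=\int_0^Tf(\gamma(t))\exp\Big(-\int_t^Ta(\gamma(r))\,dr\Big)dt .
\]
This is the radiation that leaves $M$ along $\gamma$ when $f$ is the density of a source and $a$ is the attenuation. It models single photon emission tomography (SPECT). When $a$ is known, the recovery of $f$ is well understood \cite{ABK,No,PSUZ}. In practice $a$ has to be obtained from a second scan, and this leads to the \emph{identification problem}, which goes back to Natterer \cite{Na}:

\medskip
\emph{Does $I_af$ determine both $a$ and $f$?}
\medskip

Some hypothesis is necessary, because of spherical symmetry (cf.\ \cite{So,St}). Let $M$ be a Euclidean ball and let $\tilde a\ne0$ be a radial function that vanishes to infinite order on $\p M$. Then $I_{\tilde a}1$ depends only on the distance from the line to the centre, and Abel inversion gives a smooth radial $f$, equal to $1$ on $\p M$, with $I_0f=I_{\tilde a}1$.

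Our global result shows that non-uniqueness is rare when $n\ge3$. Recall that a boundary point is \emph{umbilic} if the second fundamental form there is a multiple of the induced metric.

\begin{thm}\label{thm:global}
Suppose that $n\geq3$, that $\p M$ is strictly convex, and that $M$ carries a smooth strictly convex function. For every $a\in C^\infty(M)$ there is a residual set $\mathcal R\subset C^\infty(M)$ with the following property. Let $f\in\mathcal R$ have no zeros on $\p M$. If $\tilde a,\tilde f\in C^\infty(M)$ satisfy $I_{\tilde a}\tilde f=I_af$, and $\tilde a=a$ near every umbilic point of $\p M$, then $\tilde a=a$ and $\tilde f=f$.
\end{thm}

Convex functions exist on Euclidean domains, and under the curvature conditions collected in \cite[Section 2]{PSUZ}. If $\p M$ has no umbilic points, nothing at all is assumed about $(\tilde a,\tilde f)$. A convex surface in $\R^3$ always has umbilic points, but they can sometimes be bypassed.

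\begin{cor}\label{cor:euclid}
Let $M\subset\R^n$, $n\ge3$, be a compact domain with strictly convex boundary whose umbilic points lie in a hyperplane, for example an ellipsoid in $\R^3$ that is not a ball. For every $a$, and every $f\in\mathcal R$ without zeros on $\p M$, the function $I_af$ determines $(a,f)$ among all smooth pairs.
\end{cor}

These statements involve no smallness, no analyticity and no closeness of the two pairs. They have two limitations. They say nothing about $n=2$, and for a general body in $\R^3$ we do not know whether the condition at the umbilic points can be removed.

The local result needs no genericity. The radial example shows that it can fail at an umbilic point.

\begin{thm}\label{thm:local}
Let $n\ge3$. Suppose that $\p M$ is strictly convex and not umbilic at $p$, and that $f(p)\neq0$. If $I_{\tilde a}\tilde f=I_af$ on all geodesics with endpoints on $\p M$ that lie in some neighbourhood of $p$, then $\tilde a=a$ and $\tilde f=f$ near $p$.
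\end{thm}

The genericity in Theorem \ref{thm:global} comes from an explicit condition. Let $X$ be the geodesic vector field on the unit sphere bundle $SM$, and let $u$ be the radiation field:
\begin{equation}\label{eq:transport}
(X+a)u=f,\qquad u=0\ \text{ on inward pointing vectors at }\p M .
\end{equation}
Under the hypotheses of Theorem \ref{thm:global} no geodesic is trapped \cite[Lemma 2.1]{PSUZ}, and $u$ is smooth over the interior $M^\circ$. We extend $u(z,\cdot)$ to $T_zM\setminus0$ so that it is positively homogeneous of degree zero.

\begin{Def*}
A point $z\in M^\circ$ is \emph{exceptional} for $(a,f)$ if there are $v\in S_zM$ and a complex hyperplane $\Pi\subset T_zM\otimes\C$ containing $v$ such that the Taylor series of $u(z,\cdot)$ at $v$ is constant on $\Pi$. A point of $\p M$ is \emph{exceptional} if it is umbilic or a zero of $f$. We write $\E$ for the set of exceptional points.
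\end{Def*}

In the radial example every point is exceptional, since $u(z,\cdot)$ is constant on the directions tangent to the sphere through $z$.

\begin{thm}\label{thm:structure}
Let $(M,g)$ be as in Theorem \ref{thm:global} and let $\varphi$ be any smooth strictly convex function on $M$. Suppose that $I_{\tilde a}\tilde f=I_af$ and that $h=(\tilde f-f,\tilde a-a)$ is not identically zero. Then every point at which $\varphi|_{\supp h}$ attains its maximum belongs to $\E\cap\supp(\tilde a-a)$.
\end{thm}

The strategy is the one that Paternain, Salo, Uhlmann and Zhou \cite{PSUZ} used for connections and Higgs fields. A pseudo-linearization turns equality of the data into the vanishing of a ray transform whose matrix weight depends on both unknown pairs. That transform is inverted locally at a convex point, whatever the weight is, by the exponential conjugation of Uhlmann and Vasy \cite{UV}. A strictly convex function then carries the local result through the manifold.

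The weights in \cite{PSUZ} are invertible matrices. Ours is a multiple of the row $(1,-u)$, so it has a kernel at every point. We produce the missing rows by differentiating the weight along the directions annihilated by a complex covector; in flat space this is what John's operator \cite{Jo} does. The covector is complex because of the exponential conjugation. In place of the scattering calculus we use a large parameter, as in \cite{Va}, and Gaussian wave packets, which are familiar from analytic microlocal analysis \cite{Sj,MST}. At the boundary $u$ is singular, and a parabolic rescaling reduces the problem to a model that is degenerate only at umbilic points.

Earlier work on the identification problem deals mostly with the plane. Natterer \cite{Na} treated finite sums of point sources. Hertle \cite{He} and Solmon \cite{So} studied constant attenuation, and Holman and Richardson \cite{HR} attenuations with finitely many values. Courdurier, Monard, Osses and Romero \cite{CMOR} added single scattering data. The closest work to ours is that of Stefanov \cite{St}, continued in \cite{LQS}. He identified the linearization as a sum of two weighted transforms and analysed it microlocally. He also proved uniqueness and stability among nearby pairs, assuming a nontrapping condition for an associated Hamiltonian flow and injectivity of the linearization. We know of no earlier global uniqueness theorem, in any dimension, for a generic smooth source and an unknown smooth attenuation.

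Section \ref{sec:generic} shows that interior exceptional points are generically absent. Section \ref{sec:setting} contains the pseudo-linearization and the rescaling. The linear estimate behind all the theorems is proved in Section \ref{sec:linear}. Section \ref{sec:boundary} proves Theorem \ref{thm:local}, and Section \ref{sec:global} proves the global statements. Section \ref{sec:further} treats positron emission tomography and an explicit example.

\section{Exceptional points}\label{sec:generic}

In this section $(M,g)$ is as in Theorem \ref{thm:global} and $a$ is fixed, so that $u$ depends linearly on $f$.

\begin{lemma}\label{lem:generic}
Let $K\subset O\subset M^\circ$ with $K$ compact and $O$ open. There is an open set $\mathcal G_K\subset C^\infty(M)$ such that $\E\cap K=\emptyset$ for $f\in\mathcal G_K$, and every $f$ can be moved into $\mathcal G_K$ by adding an arbitrarily small element of $C_c^\infty(O)$. In particular, $\E\subset\p M$ for all $f$ in a residual set $\mathcal R$.
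\end{lemma}

\begin{proof}
Let $Z$ be the manifold of triples $(z,v,w)$ with $z\in O$, $v\in S_zM$, and $w$ a unit vector in $v^\perp\otimes\C$. Its dimension is $4n-4$. Put $J=4n-3$, and let $c(z,v,w;f)\in\C^J$ be the vector of coefficients of $\sigma,\dots,\sigma^J$ in the formal series $u(z,v+\sigma w)$. Let $\mathcal G_K$ be the set of $f$ for which $c$ has no zero with $z\in K$. This set is open. Since $n\geq3$, every complex hyperplane containing $v$ contains such a $w$. Hence $\E\cap K=\emptyset$ for $f\in\mathcal G_K$.

Fix $(z,v,w)\in Z$. The maximal geodesic $\gamma$ with $\dot\gamma(0)=v$ has finitely many self-intersections. So there is a small $t_0<0$ for which $\gamma(t_0)$ lies in $O$ and in a normal neighbourhood of $z$, and is visited by $\gamma$ only once. Suppose that $f$ is supported close to $\gamma(t_0)$, and use polar coordinates centred at $z$. For $v'$ near $v$, the value $u(z,v')$ is then the radial integral of $f$ against a smooth positive weight. By choosing $f$ we can therefore prescribe the germ of $u(z,\cdot)$ at $v$.

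Take a real linear form $\ell$ on $v^\perp$ with $\ell(w)\ne0$. Choose $f_1,\dots,f_J\in C_c^\infty(O)$ so that the field of $f_j$ satisfies $u(z,v+b)=\ell(b)^j$ for small $b\in v^\perp$. The $J\times J$ matrix with columns $c(\,\cdot\,;f_j)$ is invertible at $(z,v,w)$, and hence on a neighbourhood $V$ of this point in $Z$.

For any $f$, the equation $c(\,\cdot\,;f+\sum t_jf_j)=0$ now defines a smooth map $t:V\to\C^J$. The range of $\Re t$ has measure zero in $\R^J$, because $\dim V<J$. So there are arbitrarily small $t\in\R^J$ for which $c(\,\cdot\,;f+\sum t_jf_j)$ has no zero in $V$. Cover the part of $Z$ over $K$ by finitely many compact sets, each contained in such a $V$, and perturb once for each of them. This proves the density statement. Finally, let $\mathcal R$ be the intersection of the sets $\mathcal G_K$ over a compact exhaustion of $M^\circ$.
\end{proof}

\section{Geometric setting}\label{sec:setting}

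From now on $h_1=\tilde f-f$, $h_2=\tilde a-a$ and $h=(h_1,h_2)$. If $\tilde u$ is the radiation field of $(\tilde a,\tilde f)$, then \eqref{eq:transport} gives
\[
(X+\tilde a)(\tilde u-u)=h_1-uh_2 .
\]
The data are the outgoing values of $u$ and $\tilde u$. Hence $I_{\tilde a}\tilde f(\gamma)=I_af(\gamma)$ if and only if
\begin{equation}\label{eq:pseudo}
\int_\gamma W\,(h_1-uh_2)\,dt=0,\qquad W(\gamma(t),\dot\gamma(t))=\exp\Big(-\int_t^T\tilde a(\gamma(r))\,dr\Big).
\end{equation}
This exact identity is the counterpart of the linearization in \cite{St}.

Next we describe the short geodesics near a point $p$ at which $\p M$ is strictly convex. Let $(\rho,y)$ be boundary normal coordinates centred at $p$, with $\rho$ the distance to $\p M$. Extend $g$, $a$, $\tilde a$ and $f$ smoothly to $\rho<0$. For $y_0$ near $0$ and $\eps>0$ put
\begin{equation}\label{eq:scale}
\rho=\eps^2\hat\rho,\qquad y=y_0+\eps\hat y,
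\end{equation}
and divide arclength by $\eps$. The equations for unit speed geodesics become
\begin{equation}\label{eq:model}
\hat\rho''=-\II(\hat y',\hat y')+O(\eps),\qquad \hat y''=O(\eps),\qquad|\hat y'|^2=1+O(\eps).
\end{equation}
Here $\II>0$ and $|\cdot|$ are the second fundamental form and the induced norm at $y_0$. The remainders are smooth in all variables, including $y_0$ and $\eps$, up to $\eps=0$. For $\eps=0$ the solutions are parabolas.

We only use solutions close to a parabola with vertex $(\hat\rho,\hat y)=(1,0)$. Such a solution crosses $\{\hat\rho=0\}$ twice, transversally, at times that depend smoothly on the solution and on $(y_0,\eps)$. The functions $W$ and $u/\eps$ are given by integrals that end or begin at these times. They therefore extend smoothly along the solution beyond $M$, and they are smooth in $(y_0,\eps)$ up to $\eps=0$. Moreover,
\begin{equation}\label{eq:limit}
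W=1,\qquad u/\eps=f(y_0)R\qquad\text{when }\eps=0,
\end{equation}
where $R$ is the rescaled time since the parabola entered $\{\hat\rho>0\}$.

\section{Local invertibility for weights that are not injective}\label{sec:linear}

We work near the origin of $\R^n$, $n\geq3$, and write $x$ for the first coordinate. For a unit vector $\theta\perp\p_x$, choose orthonormal linear coordinates $z=(t,y)\in\R\times\R^{n-1}$ with $t=z\cdot\theta$ and $y_1=x$. Suppose that in each such coordinate system we are given:
\begin{itemize}
\item a smooth equation $y''=F(t,y,y')$, whose solution $\gamma_\theta$ with $y(0)=y'(0)=0$ exists for $|t|\le T$;
\item smooth weights $e_1(t,y,b),\dots,e_N(t,y,b)$, defined near $\{(t,\gamma_\theta(t),\gamma_\theta'(t))\}$ and vanishing for $|t|$ close to $T$.
\end{itemize}
These data are assumed to depend smoothly on the coordinate system and on a finite dimensional parameter $\mu$. For a solution $\gamma$ close to $\gamma_\theta$ and a function $h:\R^n\to\R^N$, put
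\[
\mathcal Ih(\gamma)=\int_{-T}^T\sum_{k=1}^Ne_k(t,y(t),y'(t))\,h_k(t,y(t))\,dt .
\]
Dot products of complex vectors are bilinear. We use the following hypotheses, for every $\theta$.
\begin{enumerate}
\item[(H1)] $x''>0$ along $\gamma_\theta$.
\item[(H2)] No nonzero solution of the equation linearized along $\gamma_\theta$ vanishes both at $t=0$ and at another point of $[-T,T]$.
\item[(H3)] For every $\zeta\in\C^{n-1}\setminus0$, the Taylor series at $b=0$ of the $N$ functions $e_k(0,0,b)$ have linearly independent restrictions to $\{b\in\C^{n-1}:\zeta\cdot b=0\}$.
\end{enumerate}

\begin{prop}\label{prop:linear}
Let $\delta_0>0$, and suppose that {\rm(H1)--(H3)} hold for all $\mu$ in a compact set $\mathcal P$. There is a constant $C$ such that the following holds for all $\mu$ in a neighbourhood of $\mathcal P$. If $h$ is continuous and compactly supported, and $\mathcal Ih(\gamma)=0$ for every $\theta$ and every solution with $|y(0)|+|y'(0)|<\delta_0$, then
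\[
|h(0)|\le\frac C\tau\,\sup\,e^{\tau x}|h|\qquad\text{for all }\tau\ge1 .
\]
\end{prop}

We deduce this from an estimate for wave packets.

\begin{lemma}\label{lem:packet}
Under the same assumptions there is $A>0$ such that, for every $K$ and $l=1,\dots,N$,
\[
\Big|\int h_l(z)\,e^{i\Lambda\xi\cdot z+s\Lambda x-A\Lambda|z|^2/2}\,dz\Big|\le C_K\Lambda^{-K}\sup\,e^{s\Lambda x}|h|
\]
whenever $\Lambda\ge1$, $0\le s\le1$, $\xi\in\R^n$, $|\xi|\le2$ and $|\xi|+s\ge\frac12$.
\end{lemma}

The proof uses two facts about integrals $\int e^{i\Lambda\Psi}q\,dw$, $w\in\R^n$. Here $\Psi$ and $q$ depend smoothly on parameters, $q$ has compact support, and $\Im\Psi\geq0$. First, the integral is $O(\Lambda^{-\infty})$ if $|\p_w\Psi|+\Im\Psi>0$ on the support of $q$ \cite[Theorem 7.7.1]{Ho}. Second, suppose that $q$ is supported near a point at which $\Im\Psi=0$, $\p_w\Psi=0$ and $\p_w^2\Psi$ is invertible. Then, uniformly in the parameters,
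\begin{equation}\label{eq:statphase}
\int e^{i\Lambda\Psi}q\,dw\sim\Lambda^{-n/2}\,d\,e^{i\Lambda\Psi^0}\sum_{j\ge0}\Lambda^{-j}(L_jq)^0
\end{equation}
by \cite[Theorem 7.7.12]{Ho}. The $L_j$ are differential operators with $L_0=1$, and $d$ is a smooth nonvanishing function of the parameters. The symbol $G^0$ denotes a smooth function of the parameters alone that is congruent to $G$ modulo the ideal generated by $\p_w\Psi$.

\begin{proof}[Proof of Lemma \ref{lem:packet}]
Since $n\geq3$, we can choose $\theta$ orthogonal to $\xi$ and to $\p_x$. In the corresponding coordinates $\xi\in\R^{n-1}$. Fix $\kappa>0$ such that $x''\ge\kappa$ along all solutions close to the curves $\gamma_\theta$, and put $B=8/\kappa$. The constant $A$ will depend only on $\kappa$.

By compactness it suffices to work near one choice of coordinates and one value of $(\xi,s,\mu)$. All of these are treated as smooth parameters. We use $\sqrt s$ rather than $s$, so that $0\le s\le 2$ on a full parameter neighbourhood.

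\medskip
\emph{Step 1: test functions.} Put $\zeta=\xi-is(1,0,\dots,0)\in\C^{n-1}$ and $m=\bar\zeta/|\zeta|^2$. Let $Q:\C^{n-2}\to\{b:\zeta\cdot b=0\}$ be a unitary map that depends smoothly on $\zeta$. For $\sigma\in\R^{n-2}$ define
\[
\Phi(z)=\zeta\cdot y+\tfrac{iA}2|z|^2,\qquad\varpi(z,b,\sigma)=b+iA(t+y\cdot b)\,m-Q\sigma .
\]
Let $\Theta_r$ be the flow of the vector field $\mathcal X=\p_t+b\cdot\p_y+F\cdot\p_b$. Then
\begin{equation}\label{eq:Xphi}
\mathcal X\Phi=\zeta\cdot\varpi .
\end{equation}
Let $\chi(z,b)$ be a cutoff with small support that equals $1$ near $(0,0)$. For a smooth amplitude $\alpha(z)$, set
\[
G(z,b)=\chi(z,b)\,\alpha(z)\exp\Big(i\Lambda\big(\Phi+\tfrac{iB}2\varpi\cdot\varpi+2iB|\sigma|^2\big)\Big).
\]
Multiply $G(z,b)$ by the value of $\mathcal Ih$ on the solution through $(z,b)$, integrate in $(z,b)$, and change variables by the flow. The result is
\begin{equation}\label{eq:pair}
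\sum_k\int h_k(z)\,V_k(z,\sigma)\,dz=0,
\end{equation}
where
\[
V_k(z,\sigma)=\iint G(\Theta_r(z,b))\,e_k(z,b)\,|\det D\Theta_r|\,dr\,db .
\]
Write $(z',b')=\Theta_r(z,b)$; from now on primes refer to this point. Then $e^{-i\Lambda\zeta\cdot y}V_k$ is an oscillatory integral in $w=(r,b)$, with compactly supported amplitude and with phase
\[
\Psi=\Phi(z')-\zeta\cdot y+\tfrac{iB}2\varpi'\cdot\varpi'+2iB|\sigma|^2 .
\]
Note that $|e^{i\Lambda\zeta\cdot y}|=e^{s\Lambda x}$.

\medskip
\emph{Step 2: the phase.} By convexity, $x-x'\ge-|b'|^2/(2\kappa)$. We also have $|\varpi'-b'|\le C_1A|z'|+|\sigma|$ with an absolute constant $C_1$, and
\[
\Re(\varpi'\cdot\varpi')\ge\tfrac12|b'|^2-|\varpi'-b'|^2 .
\]
If $A\le1/(4BC_1^2)$, it follows that
\begin{align*}
\Im\Psi&=s(x-x')+\tfrac A2|z'|^2+\tfrac B2\Re(\varpi'\cdot\varpi')+2B|\sigma|^2\\
&\ge\tfrac A4|z'|^2+\tfrac B8|b'|^2+B|\sigma|^2 .
\end{align*}
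So $\Im\Psi\geq0$, and equality forces $z'=0$, $b'=0$ and $\sigma=0$. In that case $(z,b)$ lies on $\gamma_\theta$ and $\p_b\Psi=\zeta\cdot\p y'/\p b$. By (H2) the matrix $\p y'/\p b$ is invertible unless $r=0$. Thus, up to $O(\Lambda^{-\infty})$, only a neighbourhood of the point $(r,b,z,\sigma)=0$ contributes.

Put $F_0=F(0,0,0)$. For $z=0$ and $\sigma=0$, the linear part of $\varpi'$ in $(r,b)$ is $\omega=b+rF_0+iArm$. In the complex linear coordinates $(r,\omega)$, the quadratic part of $\Psi$ is
\[
r\,\zeta\cdot\omega-\tfrac12(\zeta\cdot F_0+iA)\,r^2+\tfrac{iB}2\,\omega\cdot\omega .
\]
The determinant of its Hessian is
\[
(iB)^{n-1}\big(-\zeta\cdot F_0-iA+i\,\zeta\cdot\zeta/B\big).
\]
The imaginary part of the last factor is at least
\[
s\kappa+\frac{|\xi|^2-s^2}B-A\ \ge\ \tfrac34s\kappa+\frac{|\xi|^2}B-A .
\]
This is positive for small $A$, because $|\xi|+s$ is bounded below. We now fix $A$. The critical point is then nondegenerate.

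\medskip
\emph{Step 3: stationary phase.} Let $\mathcal J$ be the ideal generated by $r$ and the components of $\varpi(z,b,\sigma)$. We have $\varpi'\equiv\varpi$ modulo $r$, so \eqref{eq:Xphi} gives
\[
\Psi-\tfrac{iA}2|z|^2-2iB|\sigma|^2\in\mathcal J^2 .
\]
Hence $\p_w\Psi$ is a smooth $n\times n$ matrix applied to the vector $(r,\varpi)$. This matrix is invertible at the critical point, because the Hessian is. So $\p_w\Psi$ generates $\mathcal J$, and in \eqref{eq:statphase} we may take $\Psi^0=\frac{iA}2|z|^2+2iB|\sigma|^2$. Since $z'\equiv z$ modulo $\mathcal J$, we obtain for $(z,\sigma)$ near $0$
\begin{equation}\label{eq:expansion}
\Lambda^{n/2}e^{2B\Lambda|\sigma|^2}V_k(z,\sigma)\sim e^{i\Lambda\Phi(z)}\sum_{j\ge0}\Lambda^{-j}(P_{jk}\alpha)(z,\sigma).
\end{equation}
For $|\sigma|=O(1/\Lambda)$, the remainder after $K$ terms is $O(\Lambda^{-K})e^{s\Lambda x}$.

The $P_{jk}$ are differential operators in $z$ whose coefficients are smooth in $(z,\sigma)$ and in the parameters. The operator $P_{0k}$ is multiplication by $d\,e_k^0$. At $z=0$ we have $\varpi=b-Q\sigma$. So the Taylor series in $\sigma$ of $e_k^0(0,\sigma)$ is that of $e_k(0,0,b)$ with $b=Q\sigma$. The point of the construction is that the exponential on the right of \eqref{eq:expansion} does not depend on $\sigma$.

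\medskip
\emph{Step 4: an injective matrix weight.} By (H3), and because $d\neq0$, there is $J$ such that the matrix
\[
E(z)=\big(\p_\sigma^\beta(d\,e_k^0)(z,0)\big)_{1\le k\le N,\ |\beta|\le J}
\]
has rank $N$ at $z=0$ and at the chosen parameter value. It therefore has a smooth right inverse nearby.

For each $|\beta|\le J$ take an amplitude $\alpha_\beta$, and apply to \eqref{eq:expansion} the divided difference in $\sigma$ of order $\beta$, at $\sigma=0$ and with step $1/\Lambda$. This multiplies the remainders by at most $C\Lambda^J$. Sum over $\beta$ and expand the divided differences on the right by Taylor's formula. We obtain functions $V_k^*$, which still satisfy \eqref{eq:pair}, with
\[
(V_k^*)_{k=1}^N\sim e^{i\Lambda\Phi}\Big(E\alpha+\sum_{j\ge1}\Lambda^{-j}P_j'\alpha\Big),\qquad\alpha=(\alpha_\beta)_{|\beta|\le J}.
\]
Here the $P_j'$ are matrices of differential operators with smooth coefficients.

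Now take $\alpha=\sum_{j<K}\Lambda^{-j}\alpha^{(j)}$, and determine the smooth functions $\alpha^{(j)}$ one after another using the right inverse of $E$. In this way we arrange that
\[
V_k^*=\delta_{kl}\,e^{i\Lambda\Phi}+O(\Lambda^{-K})\,e^{s\Lambda x}
\]
for $z$ near $0$. Outside a neighbourhood of $0$, both $e^{-s\Lambda x}V_k^*$ and $e^{-s\Lambda x}e^{i\Lambda\Phi}$ are $O(\Lambda^{-\infty})$ in $L^1$; for the first of these we use Step 2. Inserting $V_k^*$ into \eqref{eq:pair} proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:linear}]
Let $h^\tau=e^{\tau x}h$ and $S=\sup|h^\tau|$. Take $\chi_0\in C_c^\infty(\{|\xi|<2\})$ equal to $1$ for $|\xi|\le1$. For $j\ge1$ let $\chi_j(\xi)=\chi_0(\xi)-\chi_0(2\xi)$. Put $\Lambda_j=2^j\tau$ and
\[
\psi_j(z)=\Big(\frac{\Lambda_j}{2\pi}\Big)^n\int\chi_j(\xi)\,e^{i\Lambda_j\xi\cdot z}\,d\xi .
\]
The partial sums of $\sum_{j\ge0}\psi_j$ form an approximate identity, so $h(0)=\sum_j\int\psi_jh^\tau\,dz$.

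Inserting the factor $e^{-A\Lambda_j|z|^2/2}$ changes the $j$th integral by at most
\[
\tfrac12A\Lambda_jS\int|z|^2|\psi_j(z)|\,dz\le CS/\Lambda_j .
\]
With this factor inserted, the integral is bounded by $CS/\Lambda_j$. This is Lemma \ref{lem:packet} with $\Lambda=\Lambda_j$, $s=2^{-j}$ and $K=n+1$. Summing over $j$ gives the result.
\end{proof}

\section{Local uniqueness at the boundary}\label{sec:boundary}

Assume the hypotheses of Theorem \ref{thm:local}. Let $V$ be a neighbourhood of $p$ in $\p M$ on which $f\neq0$ and $\p M$ is strictly convex and not umbilic. We take $V$ so small that \eqref{eq:pseudo} holds for all short geodesics near $V$.

\begin{lemma}\label{lem:flat}
The function $h$ vanishes to infinite order on $V$.
\end{lemma}

\begin{proof}
Let $k,j\in\{0,1,\dots,\infty\}$ be the orders of vanishing of $h_1$ and $h_2$ along $V$. If $k$ is finite, write $h_1=\rho^k\alpha_1$ with $\alpha_1|_V\not\equiv0$. If $j$ is finite, write $h_2=\rho^j\alpha_2$ with $\alpha_2|_V\not\equiv0$. Apply \eqref{eq:pseudo} to a solution of \eqref{eq:model} with vertex $(1,0)$. By \eqref{eq:limit}, as $\eps\to0$,
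\[
\eps^{2k}\Big(\alpha_1(y_0)\int\hat\rho^{\,k}+O(\eps)\Big)=\eps^{2j+1}\Big(f(y_0)\,\alpha_2(y_0)\int\hat\rho^{\,j}R+O(\eps)\Big).
\]
A side with infinite order is read as $O(\eps^\infty)$. The integrals are taken over the part of the parabola in $\{\hat\rho>0\}$, and they are positive.

If $k$ and $j$ are not both infinite, one of $2k$ and $2j+1$ is strictly smaller than the other, by parity. The corresponding $\alpha_i$ must then vanish at every $y_0\in V$, which is a contradiction.
\end{proof}

Put $x=1-\hat\rho$, and write a direction at the point $(x,\hat y)=(0,0)$ as $(\lambda,\omega)\in\R\times\R^{n-1}$. We write $\II(\omega)$ for $\II(\omega,\omega)$. For $\eps=0$, the function $R$ in \eqref{eq:limit} is the positive solution of
\begin{equation}\label{eq:R}
\tfrac12R^2\,\II(\omega)-|\omega|^2=R\lambda|\omega| .
\end{equation}

\begin{lemma}\label{lem:model}
Let $y_0\in V$, let $\theta\neq0$ be real, and let $\Pi$ be a complex hyperplane containing $(0,\theta)$. Then the Taylor series of $R$ at $(0,\theta)$ is not constant on $\Pi$.
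\end{lemma}

\begin{proof}
The function $R$ is analytic. If its Taylor series is constant on $\Pi$, then \eqref{eq:R} holds with a constant $R>0$ on a neighbourhood of $(0,\theta)$ in $\Pi$. This is impossible if $\Pi$ contains the $\lambda$-axis. Otherwise $\Pi$ is the graph $\lambda=\ell(\omega)$ of a linear form on $\C^{n-1}$. Since $n-1\ge2$, the square root $|\omega|$ is not a rational function. Hence $\ell=0$ and $\II(\omega)=2|\omega|^2/R^2$. This says that $y_0$ is umbilic, contrary to the choice of $V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Suppose that $p\in\supp h$. Choose a small box $D=\{|y|\le\delta,\ 0\le\rho\le\delta\}$ whose base lies in $V$. Here $|y|$ denotes the Euclidean norm in the coordinates. Put
\[
\chi(y)=(\delta^2-|y|^2)^2,\qquad G_\tau=\Big(\frac{\chi}{\rho}\Big)^{\tau}\Big(\frac{|h_1|}{\sqrt\rho}+|h_2|\Big),\qquad\tau\ge1 .
\]
By Lemma \ref{lem:flat}, $G_\tau$ is continuous on $D$ and vanishes where $\rho=0$ or $|y|=\delta$. Let $(\rho_0,y_0)$ be a point at which it attains its maximum, which is positive. Set
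\[
\eps=\sqrt{\rho_0},\qquad\eta=\sqrt{\rho_0/\chi(y_0)},\qquad\text{so that}\quad\eps=\eta\,(\delta^2-|y_0|^2).
\]
There are points of $D$ at which $h\neq0$ and $\rho/\chi$ is as small as we like, and $|h_1|/\sqrt\rho+|h_2|$ is bounded. Comparing with these points shows that $\eta\to0$ as $\tau\to\infty$.

Rescale by \eqref{eq:scale}, and use coordinates $(x,\hat y)$ in which now
\[
x=1-\frac{\rho/\chi(y)}{\rho_0/\chi(y_0)}=1-\frac{\hat\rho}{\big(1-2\eta\,y_0\cdot\hat y-\eta^2(\delta^2-|y_0|^2)|\hat y|^2\big)^2}.
\]
The maximum point is the origin. On bounded sets, these coordinates, the equations \eqref{eq:model}, and the weights $W$ and $u/\eps$ depend smoothly on $\mu=(\eta,y_0)$. For $\eta=0$ we have $\eps=0$ and $x=1-\hat\rho$.

We apply Proposition \ref{prop:linear} with $\mathcal P=\{\eta=0,\ |y_0|\le\delta\}$. Parametrize the curves by $t=\hat y\cdot\theta$. Choose $T$ so large that the parabolas $\gamma_\theta$ lie in $\{x>2\}$, hence outside $M$, for $|t|\ge T/2$. The unknown is $H=(h_1/\eps,h_2)$, extended by zero outside $M$. We multiply it by a fixed cutoff that equals $1$ near all the arcs $\gamma_\theta$. The weights are $(W,-Wu/\eps)$, multiplied by the derivative of rescaled arclength with respect to $t$ and by a cutoff in $t$ that equals $1$ for $|t|\le T/2$. Then \eqref{eq:pseudo} gives $\mathcal IH=0$.

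We check the hypotheses at $\eta=0$. There $\hat y$ is affine in $t$ and $x''=\II(\hat y')$, which gives (H1). If a solution of the linearized equation vanishes twice, its $\hat y$-component is affine and so vanishes identically. Its $x$-component is then affine too, and it also vanishes. This is (H2). Finally, (H3) follows from \eqref{eq:limit} and Lemma \ref{lem:model}.

Let $c>0$ be the value of $|h_1|/\sqrt\rho+|h_2|$ at the maximum point, so that $|H(0)|\ge c/2$. For large $\tau$, the part of the support of the cutoff that lies in $M$ is contained in $D$. On this set, maximality gives
\[
\frac{|h_1|}{\sqrt\rho}+|h_2|\le c\,(1-x)^\tau\le c\,e^{-\tau x}.
\]
Since $\sqrt\rho/\eps=\sqrt{\hat\rho}$ is bounded there, $\sup e^{\tau x}|H|\le Cc$ with $C$ independent of $\tau$. Proposition \ref{prop:linear} now yields $c\le C'c/\tau$ for all large $\tau$, which is absurd.
\end{proof}

\section{Proof of the global results}\label{sec:global}

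\begin{proof}[Proof of Theorem \ref{thm:structure}]
Let $p$ be a maximum point of $\varphi|_{\supp h}$, and normalize so that $\varphi(p)=0$. We assume that $p\notin\E$ or $p\notin\supp h_2$, and derive a contradiction.

\medskip
\emph{The case $p\in\p M$.} If $p\notin\E$, then Theorem \ref{thm:local} gives $h=0$ near $p$, which is impossible. If $p\notin\supp h_2$, then \eqref{eq:pseudo} reads $\int_\gamma Wh_1\,dt=0$ for short geodesics near $p$. Extend $\tilde a$ across $\p M$. Then $W$ agrees, up to a factor that is constant on each geodesic, with a smooth positive weight. By \cite[Theorem 1.3]{PSUZ}, in dimension $\geq3$ the ray transform with a smooth invertible weight is locally injective at a strictly convex boundary point. Hence $h_1=0$ near $p$, which is again impossible.

\medskip
\emph{The case $p\in M^\circ$.} We have $d\varphi(p)\ne0$. Otherwise $p$ would be a strict local minimum of $\varphi$, and hence an isolated point of $\supp h$. Put
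\[
x=\varphi-\delta\,\operatorname{dist}(\cdot,p)^2,
\]
with $\delta>0$ so small that $x$ is strictly convex near $p$. Complete $x$ to a coordinate system centred at $p$. For a point $\mu$ near $p$, translate the coordinates so that $\mu$ is the origin, and parametrize geodesics by $t=z\cdot\theta$.

For $\mu=p$ and small $T$, the geodesics $\gamma_\theta$ satisfy (H1) and (H2). For $T/2\le|t|\le T$ the function $\varphi$ is positive along $\gamma_\theta$ and has positive derivative with respect to $|t|$. The same is true along all nearby geodesics. By convexity, their continuations stay in $\{\varphi>0\}$, where $h=0$, until they reach $\p M$. So on these geodesics \eqref{eq:pseudo} involves only the interval $|t|\le T/2$.

If $p\notin\E$, we use the two weights $(W,-Wu)$. They satisfy (H3) by the definition of $\E$. If $p\notin\supp h_2$, we shrink $T$ so that $h_2=0$ near all the arcs $\gamma_\theta$, and use the single weight $W>0$. In both cases we multiply the weights by the derivative of arclength and by a cutoff in $t$.

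Let $\vartheta$ be a cutoff supported in the coordinate patch and equal to $1$ near all the arcs. In the second case we also choose $\vartheta$ so that $\vartheta h_2=0$. Proposition \ref{prop:linear} with $\mathcal P=\{p\}$ gives
\begin{equation}\label{eq:max}
e^{\tau x(\mu)}|h(\mu)|\le\frac C\tau\,\sup\,e^{\tau x}|\vartheta h|\qquad\text{for $\mu$ near $p$ and $\tau\ge1$.}
\end{equation}

Let $\mu_\tau$ be a point at which the supremum is attained. On $\supp h$ we have $x\le-\delta\operatorname{dist}(\cdot,p)^2$, while $p\in\supp h$ and $x(p)=0$. Hence the supremum is positive, and $\mu_\tau\to p$ as $\tau\to\infty$. Taking $\mu=\mu_\tau$ in \eqref{eq:max} gives $1\le C/\tau$ for all large $\tau$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global}]
Let $\mathcal R$ be the set in Lemma \ref{lem:generic}. If $f\in\mathcal R$ has no zeros on $\p M$, then $\E$ is the set of umbilic points. By assumption this set does not meet $\supp h_2$. So $h=0$ by Theorem \ref{thm:structure}.
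\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:euclid}]
We show that in Euclidean space, equality of the data implies
\begin{equation}\label{eq:hull}
\supp h\subset\overline{\operatorname{conv}}\,\E .
\end{equation}
Otherwise there is a closed ball, with centre $z_0$ say, that contains $\E$ but not $\supp h$. The maximum points of $|z-z_0|^2$ on $\supp h$ then lie outside $\E$, contrary to Theorem \ref{thm:structure}.

Under the hypotheses of the corollary, $\E$ lies in a hyperplane. By \eqref{eq:hull}, $\supp h$ has empty interior, and so $h=0$. The assertion about the umbilic points of an ellipsoid is checked in the proof of Proposition \ref{prop:ellipsoid} below.
\end{proof}

\begin{rem*}
The argument also covers sources that vanish near $\p M$. Suppose that $a$ is known outside a compact set $K\subset M^\circ$. By Theorem \ref{thm:structure}, the pair $(a,f)$ is then determined whenever $f$ lies in the open dense set $\mathcal G_K$ of Lemma \ref{lem:generic}. If $f\geq0$ and $f>0$ on $K$, the perturbation into $\mathcal G_K$ can be made without changing the sign or the support of $f$.
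\end{rem*}

\section{Further applications}\label{sec:further}

\subsection{Positron emission tomography}

In positron emission tomography two photons leave in opposite directions, and the measured quantity is
\[
P_af(\gamma)=\exp\Big(-\int_\gamma a\Big)\int_\gamma f .
\]
Three-dimensional scanners record a four-parameter family of lines, so the case $n=3$ is the natural one. With additional time-of-flight information, the integrals of $a$ are determined up to a constant \cite{DRN}. We use no such information.

\begin{thm}
Let $u(z,v)$ now denote the integral of $f$ over the maximal geodesic through $(z,v)$, and define $\E$ using this function. Then Theorems \ref{thm:global}, \ref{thm:local} and \ref{thm:structure} and Corollary \ref{cor:euclid} hold with $P_af$ in place of $I_af$.
\end{thm}

\begin{proof}
Let $Y$ be the smooth positive function $(e^r-1)/r$ evaluated at $r=\int_\gamma h_2$. The equality $P_{\tilde a}\tilde f(\gamma)=P_af(\gamma)$ is equivalent to
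\[
\int_\gamma(h_1-Yu\,h_2)\,dt=0 .
\]
This is \eqref{eq:pseudo} with $W=1$ and with $Yu$ in place of $u$. The proof of Lemma \ref{lem:generic} is unchanged. Two other points need checking.

At the boundary, $Yu/\eps$ is smooth up to $\eps=0$. There it equals $f(y_0)R$, where $R>0$ is now the full rescaled length of the chord. So Lemma \ref{lem:flat} still holds. In place of \eqref{eq:R} we have
\[
R^2\,\II(\omega)^2=4|\omega|^2\big(\lambda^2+2\,\II(\omega)\big).
\]
Suppose that this holds with constant $R$ on an open subset of a hyperplane. Then the hyperplane is a graph $\lambda=\ell(\omega)$, and the square-free polynomial $|\omega|^2$ divides $\II(\omega)^2$. Hence it divides $\II(\omega)$, and $y_0$ is umbilic. So Lemma \ref{lem:model} holds as well.

At an interior maximum point $p$, the function $h_2$ vanishes to infinite order. The geodesic with initial velocity $v\in S_pM$ meets $\{\varphi\le0\}$ only for times of size $O(|d\varphi(v)|)$. Therefore $Y(p,v)=1+O(|d\varphi(v)|^\infty)$. It follows that $Yu$ and $u$ have the same Taylor series at every direction tangent to the level set, and (H3) holds when $p\notin\E$.
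\end{proof}

\subsection{Homogeneous ellipsoids}

Theorem \ref{thm:structure} also applies to specific pairs that are not generic.

\begin{prop}\label{prop:ellipsoid}
Let $M\subset\R^3$ be a solid ellipsoid that is not a ball, and let $a$ and $f\neq0$ be constants. Then $I_af$ determines $(a,f)$ among all smooth pairs on $M$.
\end{prop}

\begin{proof}
Write $M=\{z\cdot Az\le1\}$, where $A=\operatorname{diag}(A_1,A_2,A_3)$, $A_1\le A_2\le A_3$ and $A_1<A_3$. By \eqref{eq:hull} it suffices to show that $\E\subset\{z_2=0\}$.

Call a plane through the origin \emph{circular} if $w\cdot Aw$ is a multiple of $w\cdot w$ on it. For a real circular plane the multiple is $A_2$, by interlacing. The plane then lies in the zero set of $(A_1-A_2)w_1^2+(A_3-A_2)w_3^2$, so its normal has vanishing second component. A boundary point $z$ is umbilic exactly when $(Az)^\perp$ is circular. Hence all umbilic points satisfy $z_2=0$.

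In the interior, $u$ is an analytic function, with nonvanishing derivative, of the backward distance $R$ to $\p M$. So if $z$ is exceptional, $R$ is constant near a real unit vector $v$ on some complex plane $\Pi\ni v$. On this part of $\Pi$,
\[
R^2\,w\cdot Aw-(1-z\cdot Az)\,w\cdot w=2R\,(Az\cdot w)\sqrt{w\cdot w}.
\]
Suppose first that $w\cdot w$ is not a perfect square on $\Pi$. Then both sides vanish, so $\Pi$ is circular and $Az\cdot w=0$ on $\Pi$. Either $z=0$, or $\Pi$ is the complexification of the real plane $(Az)^\perp$. In both cases $z_2=0$.

Otherwise $\Pi$ is spanned by $v$ and a vector $m\ne0$ with $m\cdot m=m\cdot v=0$. Taking $w=v+\sigma m$ and comparing powers of $\sigma$ gives
\[
m\cdot Am=0,\qquad A(z-Rv)\cdot m=0 .
\]
The vectors $\Re m$ and $\Im m$ are orthogonal, have equal length and span $v^\perp$. So $v^\perp$ is circular, and $A(z-Rv)$ is parallel to $v$. It follows that $v_2=0$ and $(z-Rv)_2=0$, and therefore $z_2=0$.
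\end{proof}

\end{document}
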